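\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumerate}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Er}{\mathcal{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Random orthogonal matrices, random circuits,\\ and the dimension count}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Orthogonal and unitary matrices are often parametrized as products of simple factors. Such a product cannot be uniform on a Stiefel or Grassmann manifold until it has as many parameters as the manifold has dimensions. We show that, for a general class of independent random factors, this is asymptotically the only obstruction. If moments of bounded order converge quickly and successive factors act in sufficiently varied directions, then the total variation distance to uniformity vanishes just after the dimension count is reached. In particular, random quantum circuits on $n$ qubits with all-to-all connectivity have cutoff at $4^n/9$ gates, and their output states have cutoff at $2^{n+1}/9$ gates. It follows that all but a vanishing fraction of $n$-qubit unitaries can be implemented exactly with $(1+o(1))4^n/4$ CNOT gates, which matches the Shende--Markov--Bullock lower bound. Finally, products of elementary Cayley transforms with independent Cauchy parameters have cutoff at the dimension on every real Stiefel or Grassmann manifold of $\mathbb{R}^p$ whose dimension is at least $p\log^{12}p$.
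\end{abstract}

\section{Introduction}

Many problems in statistics and physics call for a random $p\times k$ matrix with orthonormal columns, or for the subspace which it spans. The real matrices of this kind form the Stiefel manifold $\mathcal V(k,p)$, of dimension $pk-k(k+1)/2$. Their column spaces form the Grassmann manifold $\mathcal G(k,p)$, of dimension $k(p-k)$. The complex analogues $\mathcal V_{\mathbb C}(k,p)$ and $\mathcal G_{\mathbb C}(k,p)$ have real dimensions $2pk-k^2$ and $2k(p-k)$. We take $1\le k\le p-1$. When $k=p-1$, the two Stiefel manifolds are copies of $SO(p)$ and $SU(p)$.

One would like to describe the uniform distribution on these manifolds through independent parameters with simple laws, using no more parameters than necessary. Hurwitz \cite{Hur} did this for the rotation group with Euler angles, whose order and distributions have to be chosen with care. Jauch, Hoff, and Dunson \cite{JHD} studied the parametrization by a single Cayley transform and used it for Markov chain Monte Carlo. They showed that the Cayley parameters of a uniform element of $\mathcal V(k,p)$ can be coupled entrywise with independent normals when $k=o(p^{1/4}/\sqrt{\log p})$.

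We ask what happens when no care is taken at all. Suppose that we multiply simple factors which are independent and identically distributed. The result is a Markov chain on the manifold, and its distribution is singular until the number of free parameters reaches the dimension. How many more steps are needed? For plane rotations the chain is Kac's walk, which was proposed as a sampler by Hastings \cite{Has}. For factors acting on two tensor components of $(\mathbb C^2)^{\otimes n}$ it is a random quantum circuit. In the second case it is not even evident that a typical matrix has a factorization of about the length that dimension counting suggests.

This article makes three contributions. First, we give general conditions under which a product with $(1+o(1))m$ parameters is uniform in total variation on a manifold of dimension $m$. The conditions involve only moments of bounded order, and they follow from known spectral gaps in our examples. Second, we deduce cutoff for random circuits on all complex Stiefel and Grassmann manifolds, and for random plane rotations on real ones with as few as polylogarithmically many columns. Third, we determine to leading order the exact circuit complexity of typical unitaries, isometries, and states.

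\section{Probability distributions on Stiefel and Grassmann manifolds}\label{sec:tools}

In this section, we set up notation which covers the real and complex cases together. All limits are taken as $p\to\infty$. Positive constants $C,c$ do not depend on $p$, and a quantity is \emph{negligible} if it decays faster than every power of $p$.

In the \emph{real setting}, $\G=SO(p)$, and its Lie algebra $\g$ carries the inner product $\tr(x^Ty)/2$. A \emph{generator} is any conjugate of $e_1e_2^T-e_2e_1^T$. In the \emph{complex setting}, $p=2^n$, $\G=SU(p)$, and the inner product is $\tr(x^*y)/p$. A generator is any conjugate of $i\,\mathrm{diag}(I_{p/2},-I_{p/2})$; an example is $i$ times a nontrivial tensor product of Pauli matrices. We put $d=\dim\G$ and write $g\cdot x=\Ad(g)x=gxg^{-1}$.

In both settings, a generator $a$ satisfies $|a|=1$, $e^{2\pi a}=I$, and $\|\ad a\|\le2$. Since $a^3=-a$, the Cayley transform of $\varphi a$ is
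\begin{equation}\label{cayley}
(I+\varphi a)(I-\varphi a)^{-1}=\exp\{2\arctan(\varphi)\,a\}.
\end{equation}
A standard Cauchy parameter $\varphi$ therefore gives a uniform angle.

Let $\M$ be a Stiefel or Grassmann manifold in either setting, and let $m\ge p-1$ be its dimension. Fix $Q_0\in\M$ with stabilizer $\mathbb H$. Let $W\subseteq\g$ be the orthogonal complement of the Lie algebra of $\mathbb H$, and let $\Pi_W$ be the projection onto $W$. Then $\dim W=m$. We regard functions and densities on $\M$ as right $\mathbb H$-invariant functions on $\G$, and we integrate with respect to the Haar probability measure. The letter $U$ always denotes a Haar element of $\G$.

For a function $F$ on $\G$, define
\[
\pi(g)F(x)=F(g^{-1}x),\qquad L_aF=\frac{d}{d\theta}\Big|_{\theta=0}\pi(e^{\theta a})F,\qquad P_aF=\frac1{2\pi}\int_0^{2\pi}\pi(e^{\theta a})F\,d\theta .
\]
The Laplacian $\Delta=-\sum_eL_e^2$, where $e$ runs over an orthonormal basis of $\g$, commutes with all translations. Unmarked norms of functions are $L^2$ norms, and $\|\nabla F\|^2=\ip{F}{\Delta F}$. For a density $f$, put
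\[
\Ent f=\int f\log f,\qquad \I(f)=\|\nabla\sqrt f\|^2 .
\]
Thus $4\I(f)$ is the Fisher information. Both functionals are convex and translation invariant.

The Ricci curvature of $\G$ is the constant $\rho$ determined by $\sum_e\ad(e)\ad(e)^T=4\rho I$. It equals $(p-2)/2$ in the real setting and $p^2/2$ in the complex setting. We use the following consequences of the Bakry--\'Emery criterion \cite[Chapters 4 and 5]{BGL}.

\begin{theorem}\label{BE}
We have $\operatorname{Var}F\le\|\nabla F\|^2/\rho$ and $\Ent f\le2\I(f)/\rho$. Moreover, $\|e^{-\tau\Delta}F\|_{L^q}\le\|F\|$ for $q=1+e^{2\rho\tau}$.
\end{theorem}

\section{The product parametrizations}

A \emph{gate with $r$ marks} is a random element $g=c\gamma$ of $\G$ obtained in two steps. First, we draw $(c,\Gamma,a_1,\dots,a_r)$ from an arbitrary distribution. Here $c\in\G$, the group $\Gamma\subset\G$ is closed and connected with dimension bounded independently of $p$, and the \emph{marks} $a_1,\dots,a_r$ are orthonormal generators in the Lie algebra of $\Gamma$. Second, we draw $\gamma$ from the Haar measure of $\Gamma$. The marks represent the parameters which the gate adds to a product.

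Let $g_1,g_2,\dots$ be independent copies of a gate, and put $X_t=g_t\cdots g_1$. We study the Markov chain $X_tQ_0$ on $\M$.

\subsection{Three kinds of gates}\label{sec:gates}

A \emph{Givens gate} is the Cayley transform \eqref{cayley} with $\varphi$ standard Cauchy and $a=e_ie_j^T-e_je_i^T$ for a uniformly chosen pair $i<j$. Its only mark is $a$, so $r=1$.

A \emph{two-qubit gate} is a Haar element of $SU(4)$ acting on a uniformly chosen pair of the $n$ tensor factors, or qubits. Its marks are the $r=9$ matrices $i\sigma\otimes\sigma'$ on this pair, where $\sigma$ and $\sigma'$ range over the Pauli matrices $\sigma_x,\sigma_y,\sigma_z$.

A \emph{dressed CNOT gate} is $(u\otimes v)\,\mathrm{CNOT}\,(u'\otimes v')$ acting on a uniformly chosen ordered pair of qubits, where $u,v,u',v'$ are independent Haar elements of $SU(2)$. Here $c=\mathrm{CNOT}\,(u'\otimes v')$ and $\Gamma=c^{-1}(SU(2)\otimes SU(2))c$. The $r=4$ marks are $ic^{-1}sc$ for $s=\sigma_x\otimes I$, $\sigma_y\otimes I$, $I\otimes\sigma_y$, $I\otimes\sigma_z$. Conjugation by CNOT sends these four matrices $s$ to
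\begin{equation}\label{cnot}
\sigma_x\otimes\sigma_x,\quad\sigma_y\otimes\sigma_x,\quad\sigma_z\otimes\sigma_y,\quad\sigma_z\otimes\sigma_z .
\end{equation}

For a fixed sequence of pairs, the products of $t$ gates of these three kinds form sets of dimension at most
\begin{equation}\label{count}
t,\qquad 9t+3n,\qquad 4t+3n,
\end{equation}
respectively. The last two counts are standard \cite{SMB}. Allow $3n$ parameters for one-qubit factors at the end of the circuit. A two-qubit gate then matters only modulo one-qubit factors on its outputs, which leaves $15-6$ parameters. Of the six parameters in the one-qubit factors entering a CNOT, two commute through it. When the count \eqref{count} is less than $m$, the law of $X_tQ_0$ is singular.

\subsection{Two conditions}

Let $a$ be a uniformly chosen mark of $g_{j+1}$, and define
\[
\Sigma_j=\E\big[(X_j^{-1}\cdot a)(X_j^{-1}\cdot a)^T\big],\qquad \delta_j=\|\Sigma_j\|\qquad(j\ge0).
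\]
This $d\times d$ matrix has trace one. Roughly, $1/\delta_j$ is the number of directions over which a mark is spread when viewed from $j$ steps earlier. We assume that there is an integer $T=T_p\ge d/\rho$ with the following properties.
\begin{enumerate}
\item[(C1)] For every fixed $q$, the norm $\|\E\Ad(X_T)^{\otimes q}-\E\Ad(U)^{\otimes q}\|$ is negligible.
\item[(C2)] One of the following holds:
\begin{enumerate}[(a)]
\item $\delta_0=1/d$ and $m\ge T\log^{10}p$;
\item $T\le(\log p)^K$ and $\sum_{j<T}\delta_j\le(\log p)^{-1/K}$ for some constant $K$.
\end{enumerate}
\end{enumerate}
Condition (C1) extends to products of more than $T$ gates, so $\Sigma_j-I/d$ is negligible for $j\ge T$. In case (a), $\Sigma_j=I/d$ for all $j$. In both cases, $m\ge T\log^{10}p$ for large $p$.

\begin{proposition}\label{verify}
Givens gates satisfy (C1) and (C2a) with $T=\lfloor p\log^2p\rfloor$ whenever $m\ge p\log^{12}p$. Two-qubit gates and dressed CNOT gates satisfy (C1) and (C2b) with $T=n^3$.
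\end{proposition}

\section{Uniformity at the dimension count}

We first review earlier work. For Kac's walk on $SO(p)$, Oliveira \cite{Oli} proved Wasserstein mixing in $O(p^2\log p)$ steps. Pillai and Smith proved total variation bounds of order $p^4\log p$ \cite{PS18} and $p^2\log p$ \cite{PS26}. Liu \cite{Liu} and Jiang \cite{Jia} obtained the order $p^2$, without a cutoff. For the first $k$ columns, Pillai, Smith, and Vaikuntanathan \cite{PSV} proved Wasserstein mixing in $O(p\log p\cdot\max(k,\log p))$ steps; a parallel version of the walk is treated in \cite{CQSYZ}. For a single column started from a coordinate vector, Jain and Mizgerd \cite{JM} found a cutoff at a constant multiple of $p\log p$. Some lower bound on $k$ is therefore needed in the real case below.

For random circuits, most results concern moments, as in the work of Brand\~ao, Harrow, and Horodecki \cite{BHH}. Haferkamp et al.\ \cite{HFKEY} used the rank of a Jacobian to show that the dimension of the set of circuits grows linearly. Neither kind of result locates the time of convergence in total variation.

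Let $\mathrm{TV}(t)$ be the supremum, over $Q_0\in\M$, of the total variation distance between the law of $X_tQ_0$ and the uniform distribution.

\begin{theorem}\label{main}
Suppose that gates with $r$ marks satisfy (C1) and (C2). Then, for every $\varepsilon>0$,
\[
\mathrm{TV}\big(\lceil(1+\varepsilon)m/r\rceil\big)\to0 .
\]
\end{theorem}

The proof has three steps, which we state here and carry out in the appendix. The first concerns the Jacobian of the product. Let $N=\lceil(1+\varepsilon)m/r\rceil$, and let $a_{t,1},\dots,a_{t,r}$ be the marks of $g_t$. Let $J$ be the matrix with columns
\begin{equation}\label{cols}
b_{t,i}=\sqrt{d/m}\;\Pi_W(X_{t-1}^{-1}\cdot a_{t,i})\in W,\qquad T<t\le N,\quad 1\le i\le r .
\end{equation}
Up to scale, these are the derivatives of $X_NQ_0$ along the marks.

\begin{proposition}\label{jac}
There is $z>0$, depending only on $\varepsilon$, such that $JJ^T\succeq zI$ on $W$ with probability tending to one.
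\end{proposition}

\begin{proposition}\label{fisher}
The law of $X_NQ_0$ is within $o(1)$ in total variation of a density $f$ with $\I(f)\le C_\varepsilon\rho m$.
\end{proposition}

The proof of Proposition \ref{jac} adapts the barrier method of \cite{BSS,SV} to dependent blocks. Proposition \ref{fisher} follows by integration by parts, as in Malliavin calculus. For Kac's walk, the use of $JJ^T$ as a Malliavin matrix and its control by matrix martingales are due to Pillai and Smith \cite{PS26}, and a resolvent method appears in \cite{Jia}.

At this point the entropy is $O(m)$. Removing a constant amount at each step would take $O(m)$ further steps, which is too many. The main part of the proof shows that $o(m)$ steps suffice.

\begin{proposition}\label{finish}
Let $f_t$ be the density of the chain at time $t$ when it starts from a density $f_0$ on $\M$ with $\I(f_0)\le C_0\rho m$. Fix $\eta,\varepsilon\in(0,1)$.
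\begin{enumerate}[(i)]
\item For large $p$, there is $t\le\eta m$ such that $\int_{\{f_t>e^{\eta m}\}}f_t\le\eta$.
\item The total variation distance between $f_{\lceil\varepsilon m\rceil}$ and the uniform density tends to zero.
\end{enumerate}
\end{proposition}

The idea is as follows. Averaging a concentrated density along a circle in a Haar direction removes a large amount of entropy. The direction of the next gate is far from Haar, and it could be one in which $f_t$ is already flat. However, $\sqrt{f_t}$ is the length of a vector-valued function whose coordinates record the last few multiples of $T$ gates. By (C1), every direction looks like a Haar direction to this function. A monotonicity argument shows that, at most times, the vector hardly turns as we move a short distance along the next circle. Analytic continuation then shows that its length decorrelates as quickly as the vector itself.

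The propositions hold for arbitrary sequences of starting points, and a Markov kernel contracts total variation. Theorem \ref{main} therefore follows from Propositions \ref{fisher} and \ref{finish}(ii).

\section{Simulating and factoring random matrices}

We say that the chain has \emph{cutoff at} $t_*$ if, for every $\varepsilon\in(0,1)$, we have $\mathrm{TV}(\lfloor(1-\varepsilon)t_*\rfloor)\to1$ and $\mathrm{TV}(\lceil(1+\varepsilon)t_*\rceil)\to0$. The two theorems of this section follow from Theorem \ref{main}, Proposition \ref{verify}, and \eqref{count}.

\subsection{Example: Random quantum circuits}

\begin{theorem}\label{circuits}
Let $\M$ be $\mathcal V_{\mathbb C}(k,2^n)$ or $\mathcal G_{\mathbb C}(k,2^n)$, with any $k=k_n$. Random two-qubit gates have cutoff at $m/9$, and random dressed CNOT gates have cutoff at $m/4$. In particular, a circuit of random two-qubit gates has cutoff at $4^n/9$ on $SU(2^n)$, and its output state has cutoff at $2^{n+1}/9$.
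\end{theorem}

A circuit on $n$ qubits \emph{implements} $Q\in\mathcal V_{\mathbb C}(k,2^n)$ if the first $k$ columns of its matrix equal $Q$ up to a global phase. One-qubit gates are free, and there are no auxiliary qubits. Shende, Markov, and Bullock \cite{SMB} showed that almost every unitary needs at least $(4^n-3n-1)/4$ CNOT gates. Explicit decompositions exceed the dimension count by a factor close to two. Their leading terms are $\frac{22}{48}4^n$ for unitaries \cite{KA} and $\frac{23}{24}2^n$ for states \cite{PB}; isometries are treated in \cite{Iten}. Numerical work on a few qubits has suggested that the dimension count is the truth \cite{RZ}. For typical targets, this is asymptotically correct.

\begin{corollary}\label{synth}
Let $Q$ be uniform on $\mathcal V_{\mathbb C}(k,2^n)$, and put $m=2^{n+1}k-k^2$. With probability tending to one, the least number of CNOT gates which implements $Q$ exactly is $(1+o(1))m/4$, and the least number of arbitrary two-qubit gates is $(1+o(1))m/9$. The CNOT count is thus $(1+o(1))4^n/4$ for unitaries and $(1+o(1))2^n/2$ for states.
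\end{corollary}

\begin{proof}
The matrices implemented with at most $t$ gates form a closed set, which contains the first $k$ columns of $X_t$. Its uniform measure is at least $1-\mathrm{TV}(t)$. Its measure is zero when the count \eqref{count} is less than $m-1$.
\end{proof}

The corollary concerns most matrices rather than all of them, and it does not give an algorithm for finding the circuit. The proof also uses all-to-all connectivity, through (C2b), so it does not cover nearest-neighbor circuits on a line.

\subsection{Example: Products of Cayley transforms}

\begin{theorem}
Let $\M$ be $\mathcal V(k,p)$ or $\mathcal G(k,p)$, and suppose that $m\ge p\log^{12}p$. Then random Givens gates have cutoff at $m$.
\end{theorem}

For instance, when $\log^{13}p\le k=o(p)$, a uniform $p\times k$ orthogonal matrix can be simulated with vanishing total variation error from $(1+o(1))pk$ independent Cauchy parameters attached to random coordinate planes. Only a vanishing fraction of the planes is ever used.

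\appendix

\section{Proofs}

\subsection{Proof of Proposition \ref{verify}}

The mark of a Givens gate is uniform on an orthonormal basis of $\g$, so $\delta_0=1/d$. The transition operator on $L^2(SO(p))$ is an average of projections, and its spectral gap is $(p+2)/\{2p(p-1)\}$ \cite{Mas}. Hence the norm in (C1) is at most $e^{-T/2p}$.

For circuits, fix $q$ and work in the representation $g^{\otimes q}\otimes\bar g^{\otimes q}$, which contains $\Ad^{\otimes q}$. Let $P_{ij}$ be the projection onto the vectors fixed by $SU(4)$ acting on qubits $i$ and $j$. By \cite[Theorem 5]{BHH}, the average of $P_{i,i+1}$ over $i<n$ has norm at most $1-c_q/n$ on the orthogonal complement of the $\G$-invariant vectors. Averaging over orderings of the qubits gives the same bound for two-qubit gates.

The mean of a dressed CNOT gate on qubits $i,j$ is $M_{ij}=P\,\mathrm{CNOT}\,P$, where $P$ projects onto the vectors fixed by $SU(2)\otimes SU(2)$. This operator is self-adjoint. An eigenvector with eigenvalue $\pm1$ is fixed by $SU(2)\otimes SU(2)$ and by its CNOT conjugate, and these groups generate $SU(4)$. Since $M_{ij}$ acts on a tensor factor whose dimension depends only on $q$,
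\[
-(1-c_q')I\preceq M_{ij}\preceq I-c_q'(I-P_{ij})
\]
for some $c_q'>0$. Thus the bound $1-c_q/n$ holds for both kinds of gate, after decreasing $c_q$. This gives (C1) with $T=n^3$.

For both kinds of gate, $\Sigma_0$ is a multiple of the projection onto the span of the $9\binom n2$ Pauli products involving exactly two qubits. For dressed CNOT gates, this follows by averaging \eqref{cnot} over $u'$ and $v'$. Since $\Sigma_{j+1}=\E[\Ad(g)^T\Sigma_j\Ad(g)]$, we have $\delta_j\le\delta_0\le n^{-2}$. The case $q=2$ gives $\delta_j\le1/d+e^{-c_2j/n}$. Therefore $\sum_{j<T}\delta_j=O(n^{-1}\log n)$, and (C2b) holds with $K=4$.

\subsection{Two lemmas on Haar directions}

\begin{lemma}\label{haar}
Let $a,a'$ be generators, let $x\in\g$, and let $A$ be a symmetric operator on $\g$. Then $\E\ip{x}{U\cdot a}^4\le C|x|^4/d^2$. The variable $\ip{U\cdot a}{A(U\cdot a')}$ has mean $\ip a{a'}\tr A/d$ and variance at most $16\|A\|_F^2/(\rho d)$.
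\end{lemma}

\begin{proof}
The mean follows from Schur's lemma. The gradient with respect to $U$ has norm at most $2|A(U\cdot a)|+2|A(U\cdot a')|$, so the variance bound follows from Theorem \ref{BE}. In the complex setting $\rho\ge d/2$, and taking $A=xx^T$ and $a'=a$ gives the fourth moment. In the real setting, $\ip x{U\cdot a}=u^Txv$ for a uniform orthonormal pair $u,v$. Conditioning on $u$ gives $\E(u^Txv)^4\le Cp^{-2}\E|xu|^4\le Cp^{-4}|x|^4$.
\end{proof}

For an irreducible representation $\lambda$, let $w_\lambda$ be a uniformly chosen eigenvalue, counted with multiplicity, of $-iL_a$ in $\lambda$. It is a symmetric integer-valued variable whose law does not depend on the generator $a$. Put $\Lambda_\lambda=\E w_\lambda^2$. Then $\Delta$ acts on $\lambda$ as the scalar $d\Lambda_\lambda$.

\begin{lemma}\label{weights}
Write $w=w_\lambda$ and $\Lambda=\Lambda_\lambda$. For all $x\ge0$,
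\[
\Pr\{|w|\ge x\}\le Ce^{-cx/(1+\sqrt\Lambda)},\qquad\Pr\{w=x\}\le C/\sqrt\Lambda,\qquad\E w^4\le C(\Lambda+\Lambda^2).
\]
\end{lemma}

\begin{proof}
Put $Y=|w|$ in the real setting and $Y=\lfloor|w|/2\rfloor$ in the complex setting. We first show that the probabilities $q_j=\Pr\{Y=j\}$ are log-concave without internal zeros, and that $\Pr\{w=x\}\le q_0$.

In the complex setting, the multiplicities are the coefficients of the Schur polynomial $s_\lambda(x,\dots,x,y,\dots,y)$. Schur polynomials are denormalized Lorentzian \cite[Theorem 3]{HMMS}, and this property is preserved when two variables are set equal \cite[Lemma 4.8]{BLP}. In two variables it says that the coefficients are log-concave without internal zeros. The claims now follow from the symmetry of $w$.

In the real setting, restriction to $SO(3)$ shows that $\Pr\{w=j\}$ is nonincreasing in $|j|$. For log-concavity we use a shifting argument, as in \cite{CP}. The variable $w$ is the bottom entry of a uniform Gelfand--Tsetlin pattern with top row $\lambda$. Replace all entries by their absolute values. The probability $\omega(x)$ of a resulting array of free entries is a product of indicators of inequalities $x_i\le x_j$ and of log-concave functions of single entries. The latter are indicators of intervals and the sign multiplicities $1,2,2,\dots$. Each factor satisfies
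\[
\omega(x)\,\omega(y)\le\omega\big((x+\mathbf 1)\wedge y\big)\,\omega\big(x\vee(y-\mathbf 1)\big),
\]
and hence so does $\omega$. If the bottom entries of $x$ and $y$ are $j-1$ and $j+1$, then both arrays on the right have bottom entry $j$. The four functions theorem \cite{AD}, applied to $x+\mathbf1$ and $y$, gives $q_{j-1}q_{j+1}\le q_j^2$.

Log-concavity implies that $S(j)=\Pr\{Y\ge j\}$ satisfies $S(i+j)\le S(i)S(j)$. Hence $S(j)\le(1-q_0)^j$, which gives $\Lambda\le C/q_0^2$ and the second bound. Chebyshev's inequality gives $S(\lceil2\sqrt\Lambda\rceil)\le1/4$ when $\Lambda>0$, and the first bound follows. It implies the third when $\Lambda\ge1/4$. When $\Lambda<1/4$, we have $|w|\le2Y$ and $S(j)\le\Lambda^j$, so $\E w^4\le C\Lambda$.
\end{proof}

For a real function $F$ with isotypic components $F_\lambda$, let $\nu_F=\sum_\lambda\|F_\lambda\|^2\,\mathrm{Law}(w_\lambda)$. By Schur's lemma, $\nu_F$ is the spectral measure of $-iL_{U\cdot a}$ at $F$, averaged over $U$. Now let $b=X^{-1}\cdot a$, where $X$ is a product of at least $T$ gates independent of the generator $a$. The quantity $\|L_b^qF\|^2$ is a homogeneous polynomial of degree $2q$ in $b$, and its coefficient tensor has norm at most $\|\Delta^{q/2}F\|^2$. By (C1), for fixed $q$,
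\begin{equation}\label{moments}
\Big|\E\|L_b^qF\|^2-\int w^{2q}\,d\nu_F\Big|\le(\text{negligible})\cdot\|\Delta^{q/2}F\|^2 .
\end{equation}

\subsection{Proof of Proposition \ref{jac}}

Divide the gates into blocks. Each block consists of $T$ gates whose columns we ignore, followed by $\lceil T\log p\rceil$ gates whose columns \eqref{cols} form a matrix $V$. Let $B$ be the number of columns of $V$, and put
\[
\beta=B/m\le C\log^{-9}p,\qquad L=\log^3p .
\]
Within a block, $\E$ denotes expectation given the earlier blocks. By (C1), in a polynomial expression of bounded degree, we may replace the product of the ignored gates by $U$ with negligible error. In particular, $\E VV^T=\beta I$ up to a negligible error. For an operator $A$ on $W$, write $\bar A=\tr A/m$.

Let $T_0=0$ in case (a) and $T_0=T$ in case (b). Call two gates \emph{near} if their indices differ by at most $T_0$, and \emph{far} otherwise.

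\begin{lemma}\label{block}
Let $A$ be determined by the earlier blocks, with $0\preceq A\preceq LI$ and $\bar A\le C$. Then $\E[VV^TAVV^T]\preceq\beta(\bar A+o(1))I$, uniformly in $A$.
\end{lemma}

\begin{proof}
Write the columns as $b_i=\sqrt{d/m}\,\Pi_W\tilde a_i$, where $\tilde a_i$ is the conjugated mark in \eqref{cols}. For a unit vector $x\in W$, we must bound
\[
\sum_{i,j}\E\big[\ip x{b_i}\ip x{b_j}\,b_i^TAb_j\big].
\]
For a far pair, condition on the gates up to and including the earlier one. The later column has second moment matrix $I/m$ up to a negligible error, so the term is $x^TAx/m^2$ up to a negligible error. Far pairs contribute $O(\beta^2L)=o(\beta)$.

For a near pair, average first over the ignored gates, which do not affect $\ip{\tilde a_i}{\tilde a_j}$. By Lemma \ref{haar} and $d/\rho\le T$, the variable $b_i^TAb_j$ is within $CL\sqrt{T/m}$ of $\bar A\ip{\tilde a_i}{\tilde a_j}$ in $L^2$. The variable $\ip x{b_i}\ip x{b_j}$ has mean $\ip{\tilde a_i}{\tilde a_j}/m$ and $L^2$ norm at most $C/m$. Near pairs therefore contribute at most
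\[
\frac{\bar A}m\sum_{\text{near}}\E\ip{\tilde a_i}{\tilde a_j}^2+C\beta(T_0+1)L\sqrt{T/m}.
\]
The last term is $o(\beta)$ by (C2). The marks of one gate are orthonormal, so the sum is at most $B(1+2r\sum_{j<T_0}\delta_j)=B(1+o(1))$.
\end{proof}

Fix $\zeta=\min(\varepsilon/6,1/100)$. We use $\lceil(1+4\zeta)/\beta\rceil$ blocks to lift most of the eigenvalues, and then $\lceil\zeta/\beta\rceil$ blocks to lift the rest. These blocks contain fewer than $N$ gates when $p$ is large.

\medskip\noindent\emph{Most eigenvalues.} Let $M$ be the running sum of the matrices $VV^T$. We maintain a number $y$ and a subspace of $W$ on which the compression of $M-yI$ is at least $I/L$. Let $R$ be the inverse of this compression, extended by zero. Initially $M=0$, $y=-\zeta$, and the subspace is $W$. For each block we perform three operations.

First, we add $VV^T$ to $M$. This replaces $R$ by $R'=R-RV(I+V^TRV)^{-1}V^TR$ and lowers the trace by
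\[
D=\tr\big[V^TR^2V(I+V^TRV)^{-1}\big]\in[0,BL].
\]
Put $\kappa=1/(1+\bar R)$. Every positive definite $S$ satisfies $S^{-1}\succeq2\kappa I-\kappa^2S$. So, as long as $\bar R\le1+1/\zeta$, Lemma \ref{block} gives
\[
\E D\ge\beta\tr R^2\,\{2\kappa-\kappa^2-\kappa^2\bar R-o(1)\}\ge\beta\tr R^2\Big\{\frac{\zeta}{1+2\zeta}-o(1)\Big\}.
\]
Second, we increase $y$ by $\beta\zeta/(1+3\zeta)$. Since $R'\preceq R$ and $L\beta\to0$, this raises the trace by at most $(1+o(1))\beta\zeta\tr R^2/(1+3\zeta)$, which is at most $\E D$. Third, we remove from the subspace all eigenvectors of the new inverse with eigenvalue above $L$. Each removed dimension lowers the trace by at least $L$.

It follows that, until $\bar R$ first exceeds $1+1/\zeta$,
\[
\tr R+L\cdot(\text{number of removed dimensions})\le m/\zeta+\sum(\E D-D).
\]
By Doob's inequality, the maximum of the martingale on the right has $L^2$ norm $O(BL/\sqrt\beta)=O(mL\sqrt\beta)=o(m)$. With probability tending to one, $\bar R$ therefore never exceeds $1+1/\zeta$, and $O(m/L)$ dimensions are removed. The final value of $y$ is at least $\zeta^2/2$. Thus the final sum $M_1$ has $O(m/L)$ eigenvalues below $\zeta^2/2$. If $\Pi$ projects onto their eigenvectors, then
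\begin{equation}\label{bulk}
M_1\succeq\tfrac12\zeta^2(I-\Pi).
\end{equation}

\noindent\emph{The remaining eigenvalues.} For each further block we construct a matrix $0\preceq H_i\preceq VV^T$. Put $Y_i=(H_1+\dots+H_i)\Pi$, with $Y_0=0$. Let $\Pi_i$ project onto the sum of the ranges of $\Pi$ and $Y_{i-1}$, which has dimension $O(m/L)$. Set
\[
A=I+(\log^2p)\,\Pi_i,\qquad H_i=V(I+V^TAV/4)^{-1}V^T .
\]
Then $H_i\preceq4A^{-1}$ and $H_i\succeq VV^T-VV^TAVV^T/4$. Since $\bar A=1+o(1)$, Lemma \ref{block} gives
\[
\tfrac12\beta I\preceq\E H_i\preceq2\beta I,\qquad\|H_i\|\le4,\qquad\|\Pi_iH_i\Pi_i\|\le4/\log^2p .
\]

We use the following consequence of the matrix Freedman inequality \cite{Tro}. Suppose that adapted positive semidefinite $m\times m$ matrices have norm at most $24/\log^2p$, and that the sum of their conditional means has norm at most one. Then their sum differs from the sum of their conditional means by more than $x\in(0,1)$ with probability at most $2me^{-cx^2\log^2p}$.

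Applied to $\Pi H_i\Pi$, this shows that $M_2=\sum_iH_i$ satisfies $\Pi M_2\Pi\succeq\zeta\Pi/4$ with probability tending to one. Next,
\[
Y_i^TY_i-Y_{i-1}^TY_{i-1}\preceq Y_{i-1}^TH_iY_{i-1}+5\,\Pi H_i\Pi .
\]
While $\|Y_{i-1}\|\le1$, the right side has norm at most $24/\log^2p$ and conditional mean at most $12\beta I$. Stop at the first $i$ with $\|Y_i\|>1$. With probability tending to one, the stopped sum has norm at most $12\zeta+o(1)<1$. On this event we never stop, so $\|M_2\Pi\|\le1$.

Now let $x\in W$ be a unit vector. If $|x-\Pi x|\ge\zeta/20$, then \eqref{bulk} gives $x^TM_1x\ge\zeta^4/800$. Otherwise,
\[
x^TM_2x\ge\tfrac14\zeta|\Pi x|^2-2|x-\Pi x|\ge\zeta/10 .
\]
Since $JJ^T\succeq M_1+M_2$, we may take $z=\zeta^4/800$.

\subsection{Proof of Proposition \ref{fisher}}

Constants in this proof may depend on $\varepsilon$. For $T<t\le N$, extend the marks of $g_t$ to an orthonormal basis of the Lie algebra of $\Gamma_t$. For a basis element $\alpha$, let $\partial_\alpha$ be the derivative along $\gamma_t\mapsto\gamma_te^{\theta\alpha}$, and put $\tilde\alpha=X_{t-1}^{-1}\cdot\alpha$. Then $\partial_\alpha X_s=X_s\tilde\alpha$ for $s\ge t$. The index $\alpha$ runs over all $O(m)$ basis elements, and $i,j$ run over the marks.

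Let $\phi(J)$ be obtained by applying $s\mapsto s/\max(s^2,z/4)$ to the singular values of $J$. Then $\|\phi(J)\|\le C$. Also, $\phi$ is $C$-Lipschitz in the Frobenius norm, as one sees by applying the odd extension of this function to the symmetric dilation of $J$. Let $\chi\in[0,1]$ be a $C$-Lipschitz function of the $m$th singular value of $J$ which vanishes below $\sqrt z/2$ and equals one above $\sqrt z$. Proposition \ref{jac} gives $\E\chi^2\to1$. Define
\[
Z=\sqrt{d/m}\;\phi(J)^T\Pi_W\Ad(X_N)^{-1}.
\]
Its rows are indexed by the marks and its columns by basis vectors $e$ of $\g$.

Where $\chi>0$, we have $J\phi(J)^T=I$. For a smooth function $F$ on $\M$, it follows that $\sum_jZ_{je}\partial_j[F(X_N)]=-(L_eF)(X_N)$ there. Integrating by parts,
\[
\E[\chi^2L_eF(X_N)]=\E[\chi F(X_N)\,\xi_e],\qquad\xi_e=\chi\sum_j\partial_jZ_{je}+2\sum_jZ_{je}\partial_j\chi .
\]
So the law of $X_NQ_0$, weighted by $\chi^2$, has a square-integrable score. It therefore has a density whose Fisher information is at most $\sum_e\E\xi_e^2$. It remains to bound this sum by $C\rho m$.

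Two further integrations by parts give
\[
\E\Big(\sum_j\partial_jZ_{je}\Big)^2=\sum_{i,j}\E\big[\partial_iZ_{je}\,\partial_jZ_{ie}-Z_{ie}[\partial_i,\partial_j]Z_{je}\big].
\]
This holds for smooth fields, and for Lipschitz fields by approximation. The commutator vanishes unless $i$ and $j$ belong to the same gate, in which case it is a bounded combination of the $\partial_\alpha$ of that gate. Using $\|Z\|_F^2\le Cd$, $\|Z\|^2\le Cd/m$, and $|\partial_j\chi|\le C\|\partial_jJ\|_F$, we obtain
\begin{equation}\label{score}
\sum_e\E\xi_e^2\le Cd+C\frac dm\sum_\alpha\E\big(\|\partial_\alpha J\|_F^2+\|\Pi_W\ad\tilde\alpha\|_F^2\big).
\end{equation}

At least $T$ gates precede $\alpha$, so (C1) gives $\E\|\Pi_W\ad\tilde\alpha\|_F^2\le C\rho m/d$. Next,
\[
\|\partial_\alpha J\|_F^2=\frac dm\sum_j|\Pi_W[\tilde\alpha,\tilde a_j]|^2,
\]
where the sum is over the marks of later gates. A mark of a far gate has conditional second moment matrix at most $2I/d$. Together these marks contribute at most $C\,\E\|\Pi_W\ad\tilde\alpha\|_F^2$ to the mean. For a mark of a near gate, the bracket has norm at most $2$, and averaging over the first $T$ gates bounds its contribution by $C$. There are $rT_0$ such marks, and $T_0\le m/T\le\rho m/d$ for large $p$. Every term of the sum in \eqref{score} is thus at most $C\rho m/d$, and the total is at most $C\rho m$.

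\subsection{The evolution of the square root of the density}

Let $f_t$ be the densities of the chain started from a density on $\M$, so that $f_{t+1}=\E\pi(g)f_t$. Put
\[
h_t=\sqrt{f_t},\qquad D_t=\Ent f_t-\Ent f_{t+1}\ge0 .
\]
From now on, $a$ is a uniformly chosen mark of an independent gate, and $\E_a$ is the expectation over it. The first lemma is a local form of the bound of mutual information by the cutoff rate \cite{Gal}.

\begin{lemma}\label{entropy}
We have $D_t\ge\E_a\|h_t-P_ah_t\|^2$. For every set $A\subseteq\G$ and every $Y>e$,
\[
\int_Af_t\le\frac{D_t}{\log Y-1}+Y^2\,\E_a\|1_AP_ah_t\|^2 .
\]
\end{lemma}

\begin{proof}
Drop the subscript $t$. A gate $g$ with mark $a$ has the same law as $ge^{\theta a}$, so convexity gives $D\ge\E_a[\Ent f-\Ent P_af]$. Write $\bar h=P_ah$. On a circle $\{e^{\theta a}x\}$ where $f$ is normalized to have mean one, Jensen's inequality gives $\int f\log f\ge-2\log\bar h$. Integrating over the circles yields $\Ent f-\Ent P_af\ge\int h^2\log(h/\bar h)$. The function $h^2\log(h/\bar h)-h^2+h\bar h$ is nonnegative, and it is at least $(\log Y-1)h^2$ where $h>Y\bar h$. Finally, $\int(h^2-h\bar h)=\|h-\bar h\|^2$. Both claims follow.
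\end{proof}

Fix $\tau>0$ and put $\ell=\sqrt{\tau d}$. Let $S$ be an average of operators $e^{-\tau'\Delta}$ with $\tau'\ge\tau$. Define
\[
\psi=S(I+\tau\Delta)^{-1},\qquad u_t=\psi h_t .
\]
Both $S$ and $\psi$ are Markov operators which commute with translations, and $u_t$ is smooth and positive.

For $t\ge2T$, put $s=T(\lfloor t/T\rfloor-2)$, so that $2T\le t-s<3T$. For $s\le i\le s+3T$, define
\[
F_i(x)=[\pi(g_i\cdots g_{s+1})u_s](x),\qquad v_i(x)=|F_i(x)| .
\]
Here $F_i(x)$ is regarded as a vector in the Hilbert space of square-integrable functions of the gates, and $|\cdot|$ is the norm of that space. Thus $F_i$ and $v_i$ are not random. Set
\[
\Er_t=\|u_t-v_t\|^2+\tau\|\nabla(u_t-v_t)\|^2+\ell^2\,\E_a\big(\|L_aF_t\|^2-\|L_av_t\|^2\big).
\]
The last term is nonnegative. It measures how fast the direction of $F_t$ turns along the next mark.

Let $\Theta=T$ in case (a) and $\Theta=m(\log p)^{-1/K}$ in case (b). In both cases $T\le\Theta=o(m)$.

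\begin{lemma}\label{plateau}
We have $\sum_{2T\le t\le m}\Er_t\le C\Theta$, uniformly in $f_0$, $\tau$, and $S$.
\end{lemma}

\begin{proof}
Write $\|F\|_\tau^2=\|F\|^2+\tau\|\nabla F\|^2$, and put $\Phi_i=\|u_i\|_\tau^2\in[0,1]$. The vector $\pi(g_i\cdots g_{s+1})h_s$ has length $h_i$. Since $S$ has a positive kernel, $|(I+\tau\Delta)F_i|\le Sh_i=(I+\tau\Delta)u_i$. Therefore
\[
\Phi_s=\ip{(I+\tau\Delta)F_i}{F_i}\le\ip{(I+\tau\Delta)u_i}{v_i}.
\]
Expanding $\|u_i-v_i\|_\tau^2$ and using $\|v_i\|=\|u_s\|$, we obtain
\begin{equation}\label{mono}
\|u_i-v_i\|_\tau^2+\tau\big(\|\nabla v_s\|^2-\|\nabla v_i\|^2\big)\le\Phi_i-\Phi_s .
\end{equation}
Both terms on the left are nonnegative. The argument applies to any $s\le i$, so $\Phi_i$ is nondecreasing.

For $i>s$, the function $v_i$ is the length of $\pi(g_i)v_{i-1}$. Hence
\[
\mathcal Q_i(x;b)=\E|L_b\pi(g_i)v_{i-1}(x)|^2-|L_bv_i(x)|^2
\]
is a positive semidefinite quadratic form in $b\in\g$, and it is at most $|L_bF_i(x)|^2$. The integral of its trace is $e_i=\|\nabla v_{i-1}\|^2-\|\nabla v_i\|^2$. Telescoping the quantities $\E\|L_a\pi(g_t\cdots g_{i+1})v_i\|^2$ gives
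\begin{equation}\label{tele}
\E_a\big(\|L_aF_t\|^2-\|L_av_t\|^2\big)=\sum_{i=s+1}^t\int\tr[\mathcal Q_i(x)\Sigma_{t-i}]\,dx .
\end{equation}
Put $j=t-i$. We claim that $\ell^2$ times the $i$th term of \eqref{tele} is at most $\kappa_j\tau e_i$, apart from a small error in case (b), for numbers $\kappa_j$ with $\sum_{j<3T}\kappa_j\le C\Theta$. In case (a), or when $j\ge T$, we have $\delta_j\le2/d$ and may take $\kappa_j=2$.

Suppose that (b) holds and $j<T$. All our functions are right $\mathbb H$-invariant, so $\mathcal Q_i(x)$ is supported on $x\cdot W$. Let $\Pi_x$ be the projection onto this subspace. Call $x$ \emph{bad} if
\[
\big\|\Sigma_j^{1/2}\big(\tfrac dm\Pi_x-I\big)\Sigma_j^{1/2}\big\|_F>p^{-1/8}.
\]
If $x$ is not bad, then $\|\Pi_x\Sigma_j\Pi_x\|\le(m/d)(\delta_j+p^{-1/8})$. So these points are accounted for by $\kappa_j=m(\delta_j+p^{-1/8})$.

Let $b,b'$ be independent copies of $X_j^{-1}\cdot a$. The squared Frobenius norm above equals $\E\ip b{(\frac dm\Pi_x-I)b'}^2$. By Lemma \ref{haar}, its mean over Haar $x$ is at most $16T/m$. The product $X=g_i\cdots g_{s+1}$ has more than $T$ factors. By (C1) and Markov's inequality, $Xy$ is therefore bad with probability at most $p^{-1/2}$, for every $y\in\G$. Take $b$ independent of $X$. The Cauchy--Schwarz inequality and the fourth moment bound in Lemma \ref{haar} give
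\begin{align*}
\ell^2\,\E\int_{\text{bad}}|L_bF_i(x)|^2dx&=\ell^2\int\E\big[1_{\{Xy\text{ bad}\}}|L_{X^{-1}\cdot b}u_s(y)|^2\big]dy\\
&\le Cp^{-1/4}\tau\|\nabla u_s\|^2\le Cp^{-1/4}.
\end{align*}
Summed over $j<T$ and $t\le m$, the bad points contribute at most $CmTp^{-1/4}\le C\Theta$.

Now sum the other contributions to $\Er_t$ over the $T$ times $t$ which share a value of $s$. By \eqref{mono}, the result is at most $(T+\sum_{j<3T}\kappa_j)(\Phi_{s+3T}-\Phi_s)$. These differences of $\Phi$ sum to at most $3$ as $s$ runs over the multiples of $T$.
\end{proof}

The next lemma says that, when the errors $\Er_t$ are small, the next mark acts on $u_t$ as a Haar direction acts on $u_s$.

\begin{lemma}\label{transfer}
Let $\tau$ and $t$ depend on $p$, with $\ell\le1$. Suppose that $\Er_t\to0$ for $S=(e^{-i\tau\Delta}+e^{-j\tau\Delta})/2$, for each fixed pair of integers $i,j\ge1$. Then, for $S=e^{-\tau\Delta}$ and each fixed real $y$,
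\[
\E_a\ip{u_t}{\pi(e^{y\ell a})u_t}-\int\cos(y\ell w)\,d\nu_{u_s}(w)\to0 .
\]
\end{lemma}

\begin{proof}
For vectors $\xi,\xi'$ we have $|\xi\wedge\xi'|^2=|\xi|^2|\xi'|^2-\ip\xi{\xi'}^2$. For a vector-valued function $F$, put
\[
\omega(F)=\E_a\int|F\wedge\ell L_aF| .
\]

\emph{Step 1: cutting off high frequencies.} We have $|F\wedge L_aF|^2=|F|^2\{|L_aF|^2-(L_a|F|)^2\}$. By the hypothesis and the Cauchy--Schwarz inequality,
\[
\omega\big((e^{-i\tau\Delta}+e^{-j\tau\Delta})F_t\big)\to0\qquad(i,j\ge0).
\]
The map $F\mapsto F\wedge L_aF$ is quadratic. Polarization therefore gives $\omega(P(e^{-\tau\Delta})F_t)\to0$ for every fixed real polynomial $P$.

For a bounded function $\chi$, the quantities $\|\chi(\tau\Delta)F_t\|^2$ and $\E_a\|\ell L_a\chi(\tau\Delta)F_t\|^2$ are at most $C\sup\chi^2$, by \eqref{moments}. The Weierstrass theorem now shows that $\omega(F)\to0$ for
\[
F=\chi(\tau\Delta)F_t,
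\]
whenever $\chi:[0,\infty)\to[0,1]$ is continuous and has compact support. Fix such a $\chi$. Constants may depend on it until the end of the proof.

\emph{Step 2: analyticity along circles.} Let $\mu_p$ be the spectral measure of $-i\ell L_a$ at $F$, averaged over $a$. Let $\mu_p'$ be the image of $\nu_{\chi(\tau\Delta)u_s}$ under $w\mapsto\ell w$. Both measures are symmetric, and their moments differ by $o(1)$ by \eqref{moments}. Only representations with $\ell^2\Lambda_\lambda\le C$ occur in $\mu_p'$, so Lemma \ref{weights} gives $\int e^{2c|w|}d\mu_p'\le C$. Along a subsequence of any given subsequence, $\mu_p$ and $\mu_p'$ therefore converge, with all their moments, to a common limit which satisfies the same bound. We work along such a subsequence.

Choose $R_p\to\infty$ slowly, and let $\tilde F$ be the spectral projection of $F$ onto $|\ell L_a|\le R_p$. Then
\[
\E_a\|e^{c|\ell L_a|}\tilde F\|^2\le C,\qquad\E_a\big(\|F-\tilde F\|^2+\|\ell L_a(F-\tilde F)\|^2\big)\to0 .
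\]
In particular, $\omega(\tilde F)\to0$. For each $a$ and $x$, the curve $\phi(z)=\tilde F(e^{-z\ell a}x)$ is a vector-valued trigonometric polynomial which is real for real $z$. Let
\[
\Omega=\{z:|\operatorname{Re}z|<|y|+2,\ |\operatorname{Im}z|<c/2\}.
\]
The mean value inequality gives $\E_a\int\sup_\Omega|\phi|^2\,dx\le C$.

\emph{Step 3: unique continuation.} For every $\eta>0$ there is $C_\eta$ such that every curve $\phi$ of this kind satisfies
\begin{equation}\label{uc}
|\phi(0)\wedge\phi(y)|\le\eta\sup_\Omega|\phi|^2+C_\eta\int_0^1|\phi\wedge\phi'| .
\end{equation}
Indeed, otherwise there is a sequence of curves with $\sup_\Omega|\phi|=1$ for which the integral tends to zero while the left side exceeds $\eta$. The bilinear kernels $\ip{\phi(z)}{\phi(z')}$ are analytic and bounded on $\Omega^2$. By Montel's theorem they have a subsequential limit $\mathcal K$. On the real axis, $\mathcal K$ is the Gram kernel of a smooth curve in a Hilbert space, and this curve satisfies $\phi\wedge\phi'=0$ on $[0,1]$. On some subinterval the curve is therefore zero or has constant direction. There $\mathcal K(z,z)\mathcal K(z',z')=\mathcal K(z,z')^2$. This identity extends to $\Omega^2$ by analyticity, which is a contradiction at $(0,y)$.

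Integrate \eqref{uc} over $x$ and $a$. The last term becomes $C_\eta\,\omega(\tilde F)$, and $\eta$ is arbitrary. It follows that
\[
\E_a\int|F\wedge\pi(e^{y\ell a})F|\to0 .
\]
Step 2 also gives $\E_a\ip F{\pi(e^{y\ell a})F}-\int\cos(yw)\,d\mu_p'\to0$.

If $\chi=1$ on $[0,R]$, then $\|F-F_t\|\le e^{-R}$. Letting $R\to\infty$ shows that both conclusions hold with $\chi$ replaced by $1$. The vectors $F_t(x)$ have nonnegative inner products, so
\[
0\le v_t(x)v_t(x')-\ip{F_t(x)}{F_t(x')}\le|F_t(x)\wedge F_t(x')| .
\]
This proves the lemma with $v_t$ in place of $u_t$, and $\|u_t-v_t\|\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{finish} part (i)}

By convexity, $\I(f_t)\le C_0\rho m$ for all $t$. By Theorem \ref{BE}, $\sum_tD_t\le2C_0m$. Choose $Y$ with $\log Y-1=16C_0/\eta^2$, and let $\kappa>1$ be a constant to be chosen later. Put
\[
\tau_1=\frac1{\kappa\rho m},\qquad\tau_2=\frac\kappa{\rho m},\qquad\psi_i=e^{-\tau_i\Delta}(I+\tau_i\Delta)^{-1},\qquad\ell_0^2=\frac d{\rho m}\le\frac Tm\to0 .
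\]

At most $\eta m/4$ times have $D_t>8C_0/\eta$. Apply Lemma \ref{plateau} to both values of $\tau$ and to all the operators $S$ in Lemma \ref{transfer}, and add the results with weights $2^{-i-j}$. The total is $O(\Theta)=o(m)$. We can therefore choose $t\in[2T,\eta m]$ such that $D_t\le8C_0/\eta$ and the hypothesis of Lemma \ref{transfer} holds for both $\tau_1$ and $\tau_2$.

Let $\Psi=\psi_1^2-\psi_2^2$. On the representation $\lambda$ it acts as a scalar $\Psi_\lambda$, and
\[
0\le\Psi_\lambda\le\min(1,4\tau_2d\Lambda_\lambda)\le2\ell_0\sqrt{\kappa\Lambda_\lambda}.
\]
Subtracting the two conclusions of Lemma \ref{transfer}, we find for each fixed $y$ that
\[
\E_a\ip{h_t}{\Psi\,\pi(e^{y\ell_0a})h_t}=\sum_\lambda\|(h_s)_\lambda\|^2\,\Psi_\lambda\,\E\cos(y\ell_0w_\lambda)+o(1).
\]
Average this over a centered normal $y$ with fixed standard deviation $R$. The average of $\pi(e^{y\ell_0a})$ dominates $P_a$ and commutes with $\Psi$. By Lemma \ref{weights},
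\[
\E e^{-R^2\ell_0^2w_\lambda^2/2}\le\frac C{\sqrt{\Lambda_\lambda}}\Big(1+\frac1{R\ell_0}\Big).
\]
Hence $\E_a\ip{h_t}{\Psi P_ah_t}\le C\sqrt\kappa\,(\ell_0+1/R)+o(1)$. Since $R$ is arbitrary, $\E_a\|\Psi P_ah_t\|^2\to0$.

Now let $A=\{f_t>e^{\eta m}\}$, which has Haar measure at most $e^{-\eta m}$. Write
\[
P_ah_t=P_a(I-\psi_1^2)h_t+\Psi P_ah_t+\psi_2^2P_ah_t .
\]
The first term has squared norm at most $4\tau_1\I(f_t)\le4C_0/\kappa$. For the third, H\"older's inequality and the last part of Theorem \ref{BE} give
\[
\|1_A\psi_2^2P_ah_t\|^2\le\exp\{-\eta m\tanh(\rho\tau_2)\}\to e^{-\eta\kappa}.
\]
Lemma \ref{entropy} now yields
\[
\int_Af_t\le\frac\eta2+3Y^2\Big(\frac{4C_0}\kappa+e^{-\eta\kappa}\Big)+o(1).
\]
Taking $\kappa$ large proves part (i).

\subsection{Proof of Proposition \ref{finish} part (ii)}

We halve the Fisher information repeatedly, at a small cost in total variation each time.

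\begin{lemma}\label{halve}
Suppose that $\I(f_0)\le I_0$ and $f_0\le e^{B}$, and let $\log^{-5}p\le\xi\le1/8$. There is a time $t_*$ at which $f_{t_*}$ is within $3\sqrt\xi$ in total variation of a density $f'$ on $\M$ satisfying $\I(f')\le I_0/2$ and $f'\le e^B/(1-4\xi)$. This time satisfies
\begin{equation}\label{slow}
t_*\le C\xi^{-2}\,T\,(T+I_0/\rho).
\end{equation}
If (C2a) holds or $I_0\ge d$, it also satisfies
\begin{equation}\label{fast}
\min(t_*,m)\le C\xi^{-2}\{\Theta+\min(B,I_0/\rho)\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\tau=\xi/I_0$ and $S=e^{-\tau\Delta}$. For all $t$ we have
\[
\|h_t-u_t\|^2\le2\xi,\qquad\|u_t\|^2\ge1-4\xi,\qquad u_t^2\le e^B .
\]
Let $t_*$ be the first time at which $\|\nabla u_t\|^2\le I_0/4$. Then $f'=u_{t_*}^2/\|u_{t_*}\|^2$ has the stated properties.

It remains to bound $t_*$. Since $\ell^2=\xi d/I_0$, Theorem \ref{BE} gives
\begin{equation}\label{budget}
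(1+\ell^2)\Ent f_0\le2\min(B,I_0/\rho)+T .
\end{equation}
Let $s<t_*$, and let $b$ be as in \eqref{moments}. By that estimate and Lemma \ref{weights},
\begin{equation}\label{twofour}
\ell^2\,\E\|L_bu_s\|^2\ge\xi/5,\qquad\ell^4\,\E\|L_b^2u_s\|^2\le C(1+\ell^2).
\end{equation}

We have $\|L_bu_s\|^2\le\|u_s-P_bu_s\|\,\|L_b^2u_s\|$. So \eqref{twofour} implies $\E\|u_s-P_bu_s\|^2\ge c\xi^2/(1+\ell^2)$. The same bound holds for $h_s$, because $\psi$ is a contraction which commutes with $P_b$. A product of $T+1$ gates has the same law after right multiplication by $e^{\theta b}$, where $b=X_T^{-1}\cdot a$ and $a$ is a mark of its last gate. As in Lemma \ref{entropy}, the entropy therefore falls by at least $c\xi^2/(1+\ell^2)$ between times $s$ and $s+T+1$. Together with \eqref{budget}, this proves \eqref{slow}.

For \eqref{fast}, we show that a single step usually achieves the same decrease. Let $2T\le t<t_*$, and regard $F=F_t$ and $v=v_t$ as functions of the angle $\theta$ along a circle generated by $a$. For $y>0$,
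\[
v(\theta\pm y)\ge\frac{\ip{F(\theta)}{F(\theta\pm y)}}{v(\theta)}\ge v(\theta)\pm yv'(\theta)-|F(\theta\pm y)-F(\theta)\mp yF'(\theta)| .
\]
Taking $L^2$ norms gives $y\|L_av\|\le4\|v-P_av\|+y^2\|L_a^2F\|$. Optimizing over $y$, we obtain
\[
\|L_av\|^2\le16\,\|v-P_av\|\,\|L_a^2F\| .
\]
If $\Er_t\le\xi/10$, then \eqref{twofour} gives $\ell^2\E_a\|L_av\|^2\ge\xi/10$ and $\ell^4\E_a\|L_a^2F\|^2\le C(1+\ell^2)$. Hence
\[
\E_a\|v_t-P_av_t\|^2\ge c\xi^2/(1+\ell^2).
\]

Next, we claim that $\E_a\|(I-P_a)(u_t-v_t)\|^2\le2\Er_t/(1+\ell^2)$. This is immediate if $\ell\le1$, which is the case when $I_0\ge d$. Under (C2a), the left side is also at most $\E_a\|L_a(u_t-v_t)\|^2=\|\nabla(u_t-v_t)\|^2/d\le\Er_t/\ell^2$.

Consequently, if $\Er_t\le c'\xi^2$ for a small enough constant $c'$, Lemma \ref{entropy} gives
\[
D_t\ge\E_a\|u_t-P_au_t\|^2\ge c\xi^2/(1+\ell^2).
\]
By Lemma \ref{plateau}, at most $C\Theta/\xi^2$ times $t\le m$ fail this condition. Now \eqref{fast} follows from \eqref{budget}.
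\end{proof}

We may assume that $C_0\ge1$. Fix $0<\eta'\le\eta\le1/10$. Apply part (i) with $\eta'$, and replace $f_t$ by $\min(f_t,e^{\eta'm})$, renormalized. This costs at most $\eta'$ in total variation. The new density is at most $2e^{\eta'm}$ and has $\I\le2C_0\rho m$.

Now apply Lemma \ref{halve} repeatedly. At stage $j\ge1$, take
\[
\xi=\eta^2/j^4,\qquad I_0=2^{2-j}C_0\rho m .
\]
We may take $B=\eta'm+1$ at every stage. After $O(\log p)$ stages we have $\I\le\eta^2\rho$. By Theorem \ref{BE} and Pinsker's inequality, the density is then within $\eta$ of uniform. The accumulated error in total variation is at most $\eta'+3\eta\sum_jj^{-2}+\eta\le7\eta$.

It remains to add up the times. Using $\min(x,y)\le\sqrt{xy}$, we have
\[
\sum_jj^8\min\big(B,2^{2-j}C_0m\big)\le C\sqrt{C_0\eta'}\,m .
\]
In case (a), use \eqref{fast} at every stage. The terms involving $\Theta$ sum to $O(T\log^9p)=o(m)$.

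In case (b), use \eqref{fast} for $j\le j_0=(\log\log p)^2$. This is allowed because $I_0/d\ge2^{-j_0}m/T\ge1$ at these stages. The terms involving $\Theta$ sum to $O(j_0^9\Theta)=o(m)$. For $j>j_0$, use \eqref{slow}. Since $T\le(\log p)^K$, these stages take
\[
O\big(T^2\log^9p+Tj_0^82^{-j_0}m\big)=o(m)
\]
steps.

In both cases, the bounds sum to at most $\eta'm+C\eta^{-4}\sqrt{C_0\eta'}\,m+o(m)$. For $\eta'$ small enough, this is less than $\varepsilon m$; in particular, each use of \eqref{fast} bounds $t_*$ itself. Hence $f_{\lceil\varepsilon m\rceil}$ is within $7\eta$ of uniform for large $p$. Since $\eta$ is arbitrary, part (ii) follows.

\end{document}
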